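\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\lsm}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\tr}{\mathfrak t}
\newcommand{\rf}{\mathfrak r}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\supp}{supp}

\title[Rigidity of multi-solitons]{On the rigidity of multi-solitons for the focusing mass-critical NLS in one dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the focusing mass-critical NLS $iu_t+u_{xx}=-|u|^4u$, the solitary wave is expected to be the only solution which is a sum of solitons in both time directions. We prove this for two solitons with arbitrary parameters, and for any number of solitons with equal or close sizes and arbitrary distinct speeds. We deduce that two opposite solitons annihilate completely, whatever their speed. The proofs rest on an exact solution of the linearized equation.
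\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and main results}
This paper concerns the equation
\begin{equation}\label{nls}
iu_t+u_{xx}=-|u|^4u,\qquad x\in\R .
\end{equation}
Its symmetries are translations, phase rotations, Galilean boosts, the scaling $\lambda^{1/2}u(\lambda^2t,\lambda x)$, reflection in $x$, the time reversal $\bar u(-t,x)$, and the pseudo-conformal transformation
\begin{equation}\label{pct}
u\mapsto s^{-1/2}e^{iy^2/4s}\,u(-1/s,y/s).
\end{equation}
It conserves mass, momentum and energy:
\[
M=\int|u|^2,\qquad P=\Im\int\bar uu_x,\qquad E=\int\tfrac12|u_x|^2-\tfrac16|u|^6 .
\]
The ground state is $Q(x)=3^{1/4}\sech^{1/2}(2x)$. The soliton of size $\kappa_j>0$ and velocity $2\xi_j$ is
\begin{gather*}
R_j(t,x)=e^{i\varphi_j}Q_j(y_j),\qquad Q_j(y)=\kappa_j^{1/2}Q(\kappa_jy),\\
y_j=x-x_j-2\xi_jt,\qquad \varphi_j=\xi_jx+(\kappa_j^2-\xi_j^2)t+\vartheta_j .
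\end{gather*}

\begin{defn}[Multi-soliton]\label{multi}
Let $\xi_1<\dots<\xi_K$. An $H^1$ solution $u$ with maximal lifespan $(T_-,\infty)$ is a \emph{$K$-soliton} if
\begin{equation}\label{conv}
\Bigl\|u(t)-\sum_{j=1}^KR_j(t)\Bigr\|_{H^1}=O(t^{-n})\quad\text{as }t\to+\infty,\text{ for every }n.
\end{equation}
It is \emph{pure} if it is global and $\bar u(-t,x)$ is a $K'$-soliton for some $K'\ge1$ and some parameters.
\end{defn}

\begin{thm}[Existence and uniqueness, {\cite{Me1}, \cite[Theorem 1.4]{CF}}]\label{uniq}
For $K\ge2$ and any parameters there is a $K$-soliton. Two $H^1$ solutions which are defined for large $t$ and satisfy \eqref{conv} with the same $R_j$ coincide.
\end{thm}

For the integrable cubic equation all multi-solitons are pure \cite{ZS}. Without integrability one expects every collision to emit radiation; see the survey \cite{Mar}. For \eqref{nls} this reads as follows.

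\begin{conj}[Inelasticity]\label{conj}
The only pure multi-solitons of \eqref{nls} are the solitary waves.
\end{conj}

Our first result settles the conjecture for two solitons.

\begin{thm}[Two solitons never collide elastically]\label{two}
No $2$-soliton of \eqref{nls} is pure, whatever the sizes, velocities, positions and phases.
\end{thm}

For more solitons we restrict the sizes, and obtain a stronger conclusion. Put $\delta_j=\xi_{j+1}-\xi_j$ and $\delta=\min_j\delta_j$.

\begin{defn}[Admissible sizes]
The sizes are \emph{admissible} if
\[
\max_j\kappa_j^2-\min_j\kappa_j^2<\delta^2.
\]
In particular, equal sizes are admissible for all velocities.
\end{defn}

\begin{thm}[Multi-solitons radiate at arbitrarily large speeds]\label{main}
Let $u$ be a $K$-soliton with $K\ge2$ and admissible sizes. Then for every $V>0$ and both signs,
\[
\limsup_{t\downarrow T_-}\int_{\pm x>V(1+|t|)}|u(t,x)|^2\,dx>0 .
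\]
\end{thm}

Nothing is assumed here about the past of $u$. The theorem excludes convergence in $L^2$ as $t\to-\infty$, at any rate, to a sum of solitons, breathers or other localized objects of bounded speed.

In the odd class the past can be determined completely.

\begin{thm}[Annihilation]\label{annih}
Let $R$ be any soliton with nonzero velocity, and let $u$ be the $2$-soliton asymptotic to $R(t,x)-R(t,-x)$. Then $u$ is global, and there is $u_-\in L^2$ such that
\[
\|u(t)-e^{it\partial_x^2}u_-\|_{L^2}\to0\quad\text{as }t\to-\infty .
\]
\end{thm}

With time reversed, this says that a soliton which hits a Dirichlet wall disperses entirely, however slowly or quickly it arrives.

\begin{rem}
We do not prove Conjecture \ref{conj} for $K\ge3$ and inadmissible sizes. Nor do we classify all odd solutions of mass $2M(Q)$. The rate in \eqref{conv} enters only through Theorem \ref{uniq}, so it can be relaxed wherever uniqueness is known; see \cite{CSZ} for the rate $t^{-2-}$.
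\end{rem}

To place these results, we sort the earlier work by mass.

\smallskip
\textbf{Case 1.} $M(u)<M(Q)$. Solutions in $H^1$ are global by Weinstein \cite{W1}. Dodson \cite{D1} proved that all $L^2$ solutions scatter.

\smallskip
\textbf{Case 2.} $M(u)=M(Q)$. The solitary wave conjecture asserts that a solution which scatters in neither direction is the solitary wave, up to symmetries. Merle \cite{Me2} classified finite time blowup in $H^1$. Global radial $H^1$ solutions were treated by Killip, Li, Visan and Zhang \cite{KLVZ} for $d\ge4$, and by Li and Zhang \cite{LZ} for $d=2,3$. Dodson \cite{D2} proved the one-dimensional conjecture in $L^2$.

\smallskip
\textbf{Case 3.} $M(u)>M(Q)$. Here one asks whether solitary waves are still the only global solutions that radiate in neither direction, and multi-solitons are the first competitors. Rigorous descriptions of NLS collisions concern limiting regimes: fast solitons \cite{AFS}, one small soliton \cite{P}, and slow equal solitons \cite{Mo}. In the last regime the defect is smaller than any power of the speed, so an expansion in the speed cannot detect it.

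For the quartic KdV equation, Martel and Merle \cite{MM1} proved inelasticity in an explicit range of speeds by comparing spatial tails. Liu and Yang \cite{LY} recently extended this to all pairs of solitons. For the energy-critical wave equation see \cite{MM2}.

Odd solutions of \eqref{nls} with finite energy, finite variance and mass below $2M(Q)$ scatter. This follows from \eqref{pct} and Weinstein's inequality on each half-line. Thus Theorem \ref{annih} describes a minimal non-scattering solution in the odd class, and shows that, unlike the solitary wave, it scatters in one direction. Jendrej and Lawrie \cite{JL} found this phenomenon for two-bubble wave maps. Related threshold problems for NLS are studied in \cite{Ba,GI}.

\subsection{Outline of the proof}
As in \cite{MM1,LY}, we do not follow the solution through the collision. We compute its tail from the future, and show that a non-radiating past cannot produce this tail.

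The tail of a soliton is a free wave with complex wave number. It is scattered by the other solitons according to the linearized equation. A perturbation $e^{it}(e^{-i\Om t}f+e^{i\bar\Om t}\bar g)$ of $e^{it}Q$ solves that equation when
\begin{equation}\label{lin}
f''-\mu^2f+Q^4(3f+2g)=0,\qquad g''-\nu^2g+Q^4(2f+3g)=0,
\end{equation}
where $\mu^2=1-\Om$ and $\nu^2=1+\Om$. For $\Om\notin\R$ we choose $\Re\mu,\Re\nu>0$. Our starting point is that \eqref{lin} can be solved exactly.

\begin{thm}[The scattering coefficients]\label{scat}
Let $\Om$ be neither real nor purely imaginary, with $\Re\mu<2$. Then \eqref{lin} has a solution $\Psi_\Om=(f,g)$ with $g\to0$ at $\pm\infty$ and
\[
f=e^{-\mu x}+(\rf+o(1))e^{\mu x}\ \text{ at }-\infty,\qquad f=(\tr+o(1))e^{-\mu x}\ \text{ at }+\infty.
\]
With $\Lambda(z)=\dfrac{\Gamma(z-\frac12)\Gamma(z+\frac32)}{\Gamma(z)\Gamma(z+1)}$, the coefficients are
\[
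\tr=\frac{\Lambda(\frac\mu2)\,\Lambda(\frac{\nu+\mu}4)}{\Lambda(\frac{\nu-\mu}4)},\qquad \rf=\frac{\tr}{\sin(\pi\mu/2)} .
\]
In particular $\tr$, $\rf$ and $\tr^2-\rf^2$ are nonzero.
\end{thm}

Letting $\mu\to-ik$ gives the reflection probability $\sech^2(\pi k/2)$ at real wave number $k$.

Since $\rf$ never vanishes, the tail of the widest soliton bounces between the solitons infinitely often. Each bounce increases its speed and keeps its spatial decay rate. In Section \ref{S5} we expand $u$ to every exponential order in $t$. The nonlinear terms have temporal exponents strictly inside a region on whose boundary the bouncing waves lie, so they cannot cancel these waves.

In Section \ref{S6} we show that the fast waves would have to come from radiation in the past. As in the in-out arguments of \cite{KTV,LZ}, we control outgoing waves from the future and incoming waves from the past. The resulting two-time estimate is in the spirit of the unique continuation results \cite{KPV,IK}. Section \ref{S7} treats two solitons of arbitrary sizes.

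\section{Preliminaries}

\subsection{Some notation}
We write $F(u)=|u|^4u$, $\langle f,g\rangle=\int f\bar g$ and $\|f\|_\Sigma=\|f\|_{H^1}+\|xf\|_{L^2}$. A \emph{monomial} is a function $p(t,x)e^{i(kx-\omega t)}$ with $k,\omega\in\mathbb C$ and $p$ a nonzero polynomial. Monomials with the same $(k,\omega)$ are always collected. A monomial is \emph{free} if $i\partial_t+\partial_x^2$ annihilates it, which forces $\omega=k^2$. We set
\[
W^\pm_\xi=e^{i(kx-k^2t)},\qquad k=\xi\pm i .
\]
We use the following elementary fact. Suppose that the $\Phi_l$ are distinct, the $p_l$ are polynomials, and a finite sum $\sum p_l(\tau)e^{\tau\Phi_l}$ is $O(e^{-a\tau})$ as $\tau\to\infty$. Then
\begin{equation}\label{indep}
p_l=0\quad\text{whenever }\Re\Phi_l>-a .
\end{equation}

\subsection{Local theory}
We use the standard theory in $L^2$, $H^1$ and $\Sigma$ \cite{Caz}, with the Strichartz estimate $\|e^{it\partial_x^2}f\|_{L^5_tL^{10}_x}\lsm\|f\|_{L^2}$. A solution with finite $L^6_{t,x}$ norm near $T_-$ has $T_-=-\infty$ and scatters backward. For solutions in $\Sigma$, the variance $\int x^2|u|^2$ is a quadratic polynomial in $t$.

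\subsection{Properties of the ground state}
Let $L_+=-\partial_x^2+1-5Q^4$ and $L_-=-\partial_x^2+1-Q^4$. By \cite{W2}, $L_-\ge0$ with kernel $\mathbb CQ$, and $L_+\ge0$ on $Q^\perp$. With $a=f+g$ and $b=f-g$, system \eqref{lin} becomes
\begin{equation}\label{ab}
L_+a=\Om b,\qquad L_-b=\Om a .
\end{equation}

\begin{lem}\label{invert}
For $\Om\notin\R$, the operator in \eqref{lin} is invertible from $H^2\times H^2$ to $L^2\times L^2$.
\end{lem}

\begin{proof}
It is a compact perturbation of an invertible operator, so it suffices to check injectivity. A nonzero $H^2$ solution of \eqref{ab} has $a\perp Q$ and $b\notin\mathbb CQ$. Hence $\Om\langle a,b\rangle>0$ and $\Om\langle b,a\rangle\ge0$. Multiplying these gives $\Om^2\ge0$, a contradiction.
\end{proof}

\begin{lem}[{\cite[Lemma 3.7]{LZ}}]\label{conc}
Suppose $M(f_n)=M(Q)$, $\|f_n'\|_{L^2}=\|Q'\|_{L^2}$ and $E(f_n)\to0$. Then $f_n\to Q$ in $H^1$, up to translations and phases.
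\end{lem}

\section{Exact solution of the linearized equation}

Let $\Om$ be neither real nor purely imaginary, and put $S=\{\pm\mu,\pm\nu\}$. \emph{Distinct elements of $S$ have non-real difference.} Indeed, $\mu$ and $\nu$ are not real. If $\mu\pm\nu$ were real, then $\mu^2+\nu^2=2$ would make $\mu\nu$ real. Then $1-\Om^2=\mu^2\nu^2$ would be real, which is excluded.

Write $b=Q\theta$ and $w=Q'/Q=-\tanh2x$. Then $w'=-2(1-w^2)$, $w''=4ww'$ and $4Q^4=-6w'$. System \eqref{ab} is equivalent to $L_+L_-b=\Om^2b$, and
\begin{align*}
Q^{-1}L_+L_-(Q\theta)&=(\partial^2+2w\partial-6w')(\theta''+2w\theta')\\
&=\theta''''+4w\theta'''+(4w^2-2w')\theta''+(2w''-8ww')\theta'.
\end{align*}
The last two coefficients equal $4$ and $0$. So the equation is
\begin{equation}\label{theta}
\theta''''-4\tanh(2x)\,\theta'''+4\theta''=\Om^2\theta .
\end{equation}
With $\Pi(s)=\prod_{\sigma\in S}(s-\sigma)=(s^2-1)^2-\Om^2$, it takes the hypergeometric form
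\begin{equation}\label{hyp}
e^{-2x}\,\Pi(\partial+1)\theta+e^{2x}\,\Pi(\partial-1)\theta=0 .
\end{equation}
Near $\pm\infty$ there are Frobenius bases $\theta^\pm_\sigma=e^{(\sigma\pm1)x}(1+\cdots)$, $\sigma\in S$, where the dots are a power series in $e^{\mp4x}$. Up to the common factor $12^{1/4}$, the pair $(f,g)$ attached to $\theta^\pm_\sigma$ is $e^{\sigma x}$ times such a series. Its constant term is $(1,0)$ for $\sigma=\pm\mu$, and $(0,-1)$ for $\sigma=\pm\nu$.

Let $\mathcal T$ be the span of $e^{\pm i\pi s/4}$ and $e^{\pm3i\pi s/4}$. An element of $\mathcal T$ is $e^{-3i\pi s/4}$ times a cubic polynomial in $e^{i\pi s/2}$. Its values at four points distinct modulo $4$ therefore determine it and can be prescribed freely.

\begin{prop}[Connection formula]\label{connect}
The solutions of \eqref{theta} correspond bijectively to $T\in\mathcal T$ through
\[
\theta=\sum_{\sigma\in S}c(\sigma)\,T(\sigma+1)\,\theta_\sigma^+=\sum_{\sigma\in S}c(-\sigma)\,T(\sigma-1)\,\theta_\sigma^-,
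\]
where $c(\sigma)=\prod_{\sigma'\ne\sigma}\Gamma(\frac{\sigma-\sigma'}4)\prod_{\sigma'}\Gamma(\frac{\sigma'-\sigma-2}4)$ is finite and nonzero.
\end{prop}

\begin{proof}
Consider the Barnes integral
\[
\theta(x)=\frac1{8\pi i}\int_Ce^{sx}G(s)\,ds,\qquad G(s)=T(s)\prod_{\sigma\in S}\Gamma\Bigl(\frac{s-1-\sigma}4\Bigr)\Gamma\Bigl(\frac{\sigma-1-s}4\Bigr).
\]
The contour runs upward. It has the poles $\sigma+1-4n$ on its left and the poles $\sigma-1+4n$ on its right, $n\ge0$. These poles are simple and distinct. By Stirling's formula, $G$ is at most a power of $|s|$ times $e^{-\pi|\Im s|/4}$ at the ends of each vertical strip.

Since $T(s+4)=-T(s)$, we have
\[
\Pi(s+5)G(s+4)=-\Pi(s-1)G(s).
\]
Both $C$ and $C-4$ separate the two families of poles of $\Pi(s-1)G(s)$. Substituting $s\mapsto s+4$ in the first term of \eqref{hyp} thus shows that $\theta$ solves \eqref{hyp}.

Moving the contour to the left gives the expansion at $+\infty$, and moving it to the right gives the expansion at $-\infty$. The residues at $\sigma\pm1$ give the stated coefficients. The four points $\sigma+1$ are distinct modulo $4$, so every solution is obtained exactly once.
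\end{proof}

\begin{proof}[Proof of Theorem \ref{scat}]
Write $s_\mu=\sin\frac{\pi\mu}2$ and $s_\nu=\sin\frac{\pi\nu}2$, and take
\[
T(s)=-\sin\frac{\pi(s-1-\mu)}4\,\Bigl(s_\nu+\cos\frac{\pi s}2\Bigr).
\]
It vanishes at $1+\mu$, $1+\nu$ and $-1-\nu$, which removes $\theta^+_\mu$, $\theta^+_\nu$ and $\theta^-_{-\nu}$. Also
\begin{gather*}
T(-1-\mu)=(s_\nu-s_\mu)\cos\tfrac{\pi\mu}2,\\
T(\mu-1)=s_\nu+s_\mu,\qquad T(1-\mu)=s_\mu(s_\nu+s_\mu).
\end{gather*}
Dividing by the coefficient of $\theta^-_{-\mu}$ gives $\tr=s_\mu\rf$ and
\[
\rf=\frac{c(-\mu)}{c(\mu)}\cdot\frac1{\cos\frac{\pi\mu}2}\cdot\frac{\tan\frac{\pi(\nu+\mu)}4}{\tan\frac{\pi(\nu-\mu)}4}.
\]
The ratio $c(-\mu)/c(\mu)$ is the product, over $z=\frac\mu2,\frac{\mu+\nu}4,\frac{\mu-\nu}4$, of
\[
\frac{\Gamma(-z)\Gamma(z-\frac12)}{\Gamma(z)\Gamma(-z-\frac12)}=\Lambda(z)\cot\pi z .
\]
This factor is inverted by $z\mapsto-z$, and the formula for $\tr$ follows. The arguments of $\Lambda$ and $\mu$ itself are not real. Hence $\tr$, $\rf$ and $\tr^2-\rf^2=-\rf^2\cos^2\frac{\pi\mu}2$ are finite and nonzero.
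\end{proof}

\section{Reduction of the proof}\label{S4}

From now on $K\ge2$, and by scaling $\min_j\kappa_j=1$. For $0\le j\le K$, the $j$th gap is the region between solitons $j$ and $j+1$; gaps $0$ and $K$ are unbounded. We define the amplitudes $a_j(\xi)$ of $W^+_\xi$ and $b_j(\xi)$ of $W^-_\xi$ in gap $j$.

Put $a_0=b_K=0$. Put $a_j(\xi)=0$ for $\xi>\xi_j$, and $b_{j-1}(\xi)=0$ for $\xi<\xi_j$. If $\kappa_j=1$, the tails of $R_j$ give
\[
a_j(\xi_j)=12^{1/4}e^{i\vartheta_j+x_j},\qquad b_{j-1}(\xi_j)=12^{1/4}e^{i\vartheta_j-x_j}.
\]
If $\kappa_j>1$, these two values are $0$.

For $q>0$ set
\begin{equation}\label{primary}
\mu=1+iq,\qquad \Om=\kappa_j^2-\mu^2=\kappa_j^2-1+q^2-2iq .
\end{equation}
Then $W^\pm_{\xi_j\mp q}=e^{i(\varphi_j-\vartheta_j)}e^{-i\Om t}e^{\mp\mu(y_j+x_j)}$. Theorem \ref{scat} applies at $\Om/\kappa_j^2$. With its coefficients we impose
\begin{equation}\label{rec}
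\begin{aligned}
a_j(\xi_j-q)&=\tr\,a_{j-1}(\xi_j-q)+\rf\,e^{2\mu x_j}\,b_j(\xi_j+q),\\
b_{j-1}(\xi_j+q)&=\rf\,e^{-2\mu x_j}\,a_{j-1}(\xi_j-q)+\tr\,b_j(\xi_j+q).
\end{aligned}
\end{equation}
The amplitudes on the right are emitted by a neighboring soliton, with a value of $q$ smaller by at least $\delta$. So \eqref{rec} defines all amplitudes recursively, and their supports are locally finite.

\begin{lem}[The cascade is infinite]\label{infinite}
The support of $a_K$ is unbounded below.
\end{lem}

\begin{proof}
Solving \eqref{rec} for the amplitudes in gap $j-1$ gives
\begin{equation}\label{back}
\begin{aligned}
\tr\,a_{j-1}(\xi_j-q)&=a_j(\xi_j-q)-\rf\,e^{2\mu x_j}\,b_j(\xi_j+q),\\
\tr\,b_{j-1}(\xi_j+q)&=\rf\,e^{-2\mu x_j}\,a_j(\xi_j-q)+(\tr^2-\rf^2)\,b_j(\xi_j+q).
\end{aligned}
\end{equation}
Suppose that $a_K$ has finite support. Then so do all $a_j$ and $b_j$. Let $\alpha_j=\min\supp a_j$ and $\beta_j=\max\supp b_j$, with $\alpha_j=+\infty$ if $a_j=0$.

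If $b_1=\dots=b_K=0$, then \eqref{rec} at soliton $2$ gives $a_1=0$. No soliton would then have size $1$, which is false. So there is a largest $j\ge1$ with $b_j\ne0$. Since $b_{j+1}=0$, \eqref{rec} at soliton $j+1$ gives
\begin{equation}\label{ind}
b_j\neq0,\qquad \alpha_j\ge2\xi_{j+1}-\beta_j .
\end{equation}

Now assume \eqref{ind} for some $j\ge1$. For $q\ge\beta_j-\xi_j$ we have $a_j(\xi_j-q)=0$. Since $\rf$ and $\tr^2-\rf^2$ are nonzero, \eqref{back} gives $\beta_{j-1}=\beta_j$ and $\alpha_{j-1}=2\xi_j-\beta_j$. So \eqref{ind} holds for $j-1$, and $a_{j-1}\ne0$. Descending, we reach $a_0\neq0$, a contradiction.
\end{proof}

To the right of the last soliton, $|e^{i(kx-\omega t)}|$ is a constant times $e^{-\gamma t-\eta y_K}$. We call $\eta=\Im k$ the \emph{spatial rate} of the monomial, and $\gamma$ its \emph{temporal rate}. For a free monomial, $\gamma=2\eta(\xi_K-\Re k)$. Theorems \ref{main} and \ref{annih} follow from the next two propositions.

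\begin{prop}[Expansion to all orders]\label{expand}
Let $u$ be a $K$-soliton and let $N$ be large. For large $t$ there is $u_N(t)\in\Sigma$ with
\[
\|u(t)-u_N(t)\|_\Sigma\le e^{-(N-1)t}
\]
and with the following properties.
\begin{enumerate}
\item On $y_K\ge0$, $u_N$ has an expansion in monomials with $\eta>0$ and $\gamma\ge0$. For each $L$, finitely many of them have $\eta\le L$, and the remainder is $O(t^Ce^{-Ly_K})$.
\item If the sizes are admissible, all these monomials have $\eta\ge1$, and the coefficient of $W^+_\xi$ is $a_K(\xi)$ for $\xi\ge\xi_K-N$.
\end{enumerate}
\end{prop}

\begin{prop}[Fast tails require radiation]\label{tail}
Let $u$ be a $K$-soliton with admissible sizes, and suppose that $\int_{x>0}|u(t)|^2\,dx\to0$ as $t\downarrow T_-$. Then $a_K(\xi)=0$ for all sufficiently negative $\xi$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
By reflection it suffices to treat the plus sign. Suppose that the mass in $x>V(1+|t|)$ tends to $0$. After a translation and, if $T_-=-\infty$, a Galilean boost, the mass in $x>0$ tends to $0$. The sizes remain admissible. Proposition \ref{tail} now contradicts Lemma \ref{infinite}.
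\end{proof}

\begin{proof}[Proof of Theorem \ref{annih}]
The solution has mass $2M(Q)$. It is odd by Theorem \ref{uniq}, and it lies in $\Sigma$ by Proposition \ref{expand}. Translate time so that $T_-<0$, and let $v$ be the transform \eqref{pct} of $u$. It is an odd solution in $\Sigma$ for $s>s_-:=-1/T_-\ge0$.

If $\|v_y(s)\|_{L^2}$ is bounded along a sequence $s\downarrow s_-$, then $v$ extends past $s_-$. In that case $u$ has finite $L^6_{t,x}$ norm near $T_-$, and the theorem follows.

Otherwise consider $f_s=v(s)\mathbf 1_{y>0}\in H^1(\R)$. It has mass $M(Q)$ and constant energy, and $\|f_s'\|_{L^2}\to\infty$. After rescaling, Lemma \ref{conc} gives points $y(s)$ such that $\int_{|y-y(s)|>1}|f_s|^2\to0$. The variance of $v$ is bounded near $s_-$, so $y(s)$ is bounded. Hence for some $V$ the mass of $u(t)$ in $x>V|t|$ tends to $0$ as $t\downarrow T_-$. This contradicts Theorem \ref{main}.
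\end{proof}

\section{Proof of Proposition \ref{expand}}\label{S5}

We build an approximation $U_j=e^{i\varphi_j}(Q_j(y_j)+h_j(t,y_j))$ near each soliton. We match $U_j$ with $U_{j+1}$ on the ray $x=(\xi_j+\xi_{j+1})t$. The error of $U_j$ in \eqref{nls} is $e^{i\varphi_j}$ times the \emph{residual} $\mathcal L_jh_j+\mathcal N_j(h_j)$, where
\[
\mathcal L_jh=ih_t+h_{yy}-\kappa_j^2h+Q_j^4(3h+2\bar h).
\]
Here $\mathcal N_j(h)$ is a polynomial in $Q_j,h,\bar h$ which is at least quadratic in $(h,\bar h)$.

\subsection{Terms and their orders}
Let $\mathcal C$ be the algebra of smooth functions which have asymptotic expansions $\sum_lp_l(y)e^{-\sigma_l|y|}$ at both ends. The $p_l$ are polynomials, $\Re\sigma_l\to+\infty$, and the expansions may be differentiated termwise. Let $d_\pm(f)\in(-\infty,+\infty]$ be the least $\Re\sigma_l$ at $\pm\infty$.

A \emph{term} at soliton $j$ is a function $t^me^{-i\Om t}f(y_j)$ with $f\in\mathcal C$ and $\gamma:=-\Im\Om>0$. We require $d_-(f)>0$ if $j=1$, and $d_+(f)>0$ if $j=K$. We call $\Om$ its \emph{exponent}. Conjugation replaces $\Om$ by its \emph{mirror} $-\bar\Om$. The \emph{order} of the term is
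\[
\min\{\gamma,\ \gamma+\delta_{j-1}d_-(f),\ \gamma+\delta_jd_+(f)\},
\]
where entries with an undefined $\delta_0$ or $\delta_K$ are omitted. A term of order $n$ is $O(t^Ce^{-nt})$ in $\Sigma$ between the adjacent rays. The order of a product is at least the sum of the orders. Multiplication by $Q_j$ does not lower the order.

\begin{lem}\label{solve}
Let $e$ be a term of order $n$ and exponent $\Om$. Then $\mathcal L_jh=e$ is solved by a finite sum of terms of order at least $n$, with exponents $\Om$ and $-\bar\Om$. These terms satisfy
\[
d_\pm\ge\min\{d_\pm(e),\Re\mu,\Re\nu\},\qquad \mu^2=\kappa_j^2-\Om,\quad \nu^2=\kappa_j^2+\Om.
\]
\end{lem}

\begin{proof}
By descending induction on the power of $t$, it suffices to solve the rescaled system \eqref{lin} with a source in $\mathcal C\times\mathcal C$.

The constant coefficient part maps polynomials times $e^{\sigma y}$ onto functions of the same form, and $d_\pm(Q_j^4)\ge4$. So we can subtract finitely many such functions, cut off near each end, and reduce to a source which decays as fast as we please. Lemma \ref{invert} then gives an $H^2$ solution.

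Now treat the potential as a source and use variation of constants. Each repetition extends the expansion of the solution and improves its remainder by a factor $e^{-3|y|}$. So the solution lies in $\mathcal C\times\mathcal C$. Its slowest terms are bounded solutions of the constant coefficient system, with rates $\Re\mu$ or $\Re\nu$. This gives the bound on $d_\pm$, and hence the bound on the order.
\end{proof}

Near the $j$th ray, the \emph{mismatch} $D_j=U_j-U_{j+1}$ has an expansion in monomials. The order of such a monomial is its exponential decay rate in $t$ along the ray. We say that $(h_j)$ has \emph{level} $n$ if every term of every residual, and every monomial of every mismatch, has order at least $n$.

\subsection{The iteration}
We start from the cascade. For each $0<q\le N+\xi_K-\xi_1$, with $\mu,\Om$ as in \eqref{primary} and $\Psi=\Psi_{\Om/\kappa_j^2}$, we put $e^{-i\Om t}f+e^{i\bar\Om t}\bar g$ into $h_j$, where
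\[
e^{i\vartheta_j}(f,g)=a_{j-1}(\xi_j-q)e^{-\mu x_j}\Psi(\kappa_jy)+b_j(\xi_j+q)e^{\mu x_j}\Psi(-\kappa_jy).
\]
Only finitely many of these are nonzero. We call their exponents $\Om$ \emph{primary}.

These functions solve $\mathcal L_jh=0$. They have order at least $\delta$, because a wave incident from the left has $q\ge\delta_{j-1}$, and one incident from the right has $q\ge\delta_j$. So the initial level is $\delta$. By \eqref{rec}, all waves $W^\pm_\xi$ of order at most $2N$ cancel in the initial mismatches.

Suppose that the level is $n$, with $\delta\le n<N$. One round consists of two steps.

\emph{Step 1.} By Lemma \ref{solve}, add to $h_j$ terms of order at least $n$ whose image under $\mathcal L_j$ cancels the residual. The new residual has order at least $n+\delta$. The mismatches still have order at least $n$.

\emph{Step 2.} Now $(i\partial_t+\partial_x^2)D_j$ is a difference of residuals minus $F(U_j)-F(U_{j+1})$, so it has order at least $n+\delta$. Hence every monomial of $D_j$ of order less than $n+\delta$ is free. At soliton $j$, a free monomial has exponent
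\begin{equation}\label{expo}
\Om=(k-\xi_j)^2+\kappa_j^2 .
\end{equation}
At the soliton it comes from, this exponent is non-real or zero. Therefore $\Im k\ne0$.

If $\Im k>0$, multiply the monomial by a cutoff equal to $1$ for $y_{j+1}\le-1$ and $0$ for $y_{j+1}\ge0$, and add it to $U_{j+1}$. If $\Im k<0$, subtract it from $U_j$ with the opposite cutoff. This removes the monomial from $D_j$ and leaves the other mismatches unchanged.

The added terms have order at least $n$ and $\gamma\ge n+\delta|\Im k|$. Their image under $\mathcal L$ consists of a compactly supported commutator and of terms with a factor $Q^4$. So the new level is at least
\[
n+\delta\min\{1,\eta_0\},
\]
where $\eta_0$ is the least $|\Im k|$ met in this round.

\subsection{The exponents}
Write $k-\xi_j=p+i\eta$ in \eqref{expo}, so that $\gamma=-2p\eta\ge0$. When Step 2 passes a wave from soliton $j$ to a neighbor, $\eta$ is unchanged and $|p|$ grows by $\delta_j$ or $\delta_{j-1}$. We call this a \emph{transfer}.

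Call an exponent \emph{secondary} if it is carried by a term added during the iteration. In the initial approximation, the only waves which grow away from a soliton are the incident $W^\pm_\xi$, and these are matched. So up to mirrors, each secondary exponent at $j$ first arises in one of two ways:
\begin{itemize}
\item[(a)] as a sum of at least two earlier exponents at $j$ or their mirrors;
\item[(b)] by transfer of a secondary exponent, of the mirror of a primary exponent, or of the tail of a soliton of size greater than $1$.
\end{itemize}
In the last two cases of (b) we have $|\eta|>1$. For mirrors of primary exponents this holds because $\Re\Om>0$ gives $\Re\nu>\Re\mu=1$. By induction, all exponents have $\gamma\ge2\delta$.

The level reaches $N$ after finitely many rounds. To see this, let $s_m\ge1$ bound $|\Om|/\gamma$ for all exponents after $m$ rounds. Sums and mirrors do not increase this bound. A transfer increases $\gamma$, and changes $|\Om|$ by $O(1+|\Om|^{1/2})$. So we may take $s_{m+1}\le s_m+Cs_m^{1/2}$, which gives $s_m\lsm m^2$. Since $p^2\lsm s_m\gamma$, we get $|\eta|=\gamma/(2|p|)\gtrsim1/m$. The gains in level therefore have a divergent sum.

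\begin{lem}[No cancellation]\label{region}
If the sizes are admissible, every secondary exponent at $j$ satisfies
\begin{equation}\label{strict}
|\Re\Om|<\kappa_j^2-1+\gamma^2/4 .
\end{equation}
\end{lem}

\begin{proof}
Primary exponents and their mirrors give equality in \eqref{strict}. Suppose that $\Om_1$ and $\Om_2$ satisfy the non-strict inequality. Then $\Om_1+\Om_2$ satisfies the strict one, because
\[
\gamma_1\gamma_2/2\ge2\delta^2>\kappa_j^2-1.
\]
This handles (a).

In terms of $p$ and $\eta$, \eqref{strict} is equivalent to the two inequalities
\[
\eta^2>1,\qquad (1+\eta^2)(1-p^2)<2\kappa_j^2 .
\]
By induction, each wave in (b) satisfies the first of these before the transfer, and at least the non-strict form of the second. For a soliton tail this follows from $p=0$ and $|\eta|=\kappa_j$. After the transfer from soliton $j$,
\[
(1+\eta^2)(1-p^2)\le2\kappa_j^2-2\delta^2<2 .
\]
Since all sizes are at least $1$, \eqref{strict} holds at the neighbor.
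\end{proof}

\subsection{Conclusion}
At level $N$, glue the $U_j$ by cutoffs of unit width along the rays, and call the result $u_N$. Then
\[
e_N:=(i\partial_t+\partial_x^2)u_N+F(u_N)=O(t^Ce^{-Nt})\quad\text{in }\Sigma,
\]
and $u_N-\sum R_j=O(t^Ce^{-\delta t})$ in $H^1$. We correct $u_N$ by a fixed point argument, as in \cite{CL}:
\[
w(t)=-i\int_t^\infty e^{i(t-s)\partial_x^2}\bigl[F(u_N+w)-F(u_N)+e_N\bigr](s)\,ds .
\]
Work in the ball $\sup_{t\ge T_N}e^{(N-1)t}\|w(t)\|_\Sigma\le1$. The propagator has norm $O(1+|t-s|)$ on $\Sigma$. If $T_N$ is large, $\|u_N\|_{H^1}$ is bounded independently of $N$, and so is the Lipschitz constant of the bracket in $\Sigma$. The time integral contributes a factor $O(1/N)$. For large $N$ and $T_N$ the map is thus a contraction of the ball. By Theorem \ref{uniq}, $u_N+w=u$.

Property (1) holds by construction. If the sizes are admissible, Lemma \ref{region} gives $\Re\mu,\Re\nu\ge1$ for all exponents. Lemma \ref{solve} then gives $d_+\ge1$ for all terms of $h_K$. Moreover no secondary exponent is primary, so the iteration does not change the coefficient of $W^+_\xi$. This proves (2). \qed

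\section{Proof of Proposition \ref{tail}}\label{S6}

\subsection{An exterior estimate}
The next lemma makes no assumption on the solution in $y<0$.

\begin{lem}\label{ext}
There are absolute constants $\eps_0,c,r_0>0$ with the following property. Let $v$ solve \eqref{nls} on $I=[s_0,s_1]$, with $|I|\le1$ and $\sup_I\|v(s)\|_{L^2(y>0)}\le\eps_0$. Put
\[
b=\|v(s_0)\|_{L^2(y>0)}+\|v(s_1)\|_{L^2(y>0)}.
\]
Then for $r\ge2r_0$,
\[
S(I,r):=\|v\|_{L^5(I;L^{10}(y>r))}\lsm b+e^{-cr^2}.
\]
\end{lem}

\begin{proof}
We first show that for $r\ge r_0$,
\begin{equation}\label{step}
S(I,2r)\le C\bigl(b+S(I,r)^5+\eps_0e^{-cr^2}\bigr).
\end{equation}
Let $\chi=0$ for $y\le r$ and $\chi=1$ for $y\ge3r/2$. Then
\[
(i\partial_s+\partial_y^2)(\chi v)=-\chi F(v)+\partial_y(2\chi'v)-\chi''v .
\]
We split frequencies with an Ehrenpreis cutoff. Put $\lambda=r/8$, $n=\lfloor r^2/200\rfloor$ and
\[
m(\xi)=\Bigl(\frac n{2\lambda}\Bigr)^n\sum_{l=0}^n(-1)^l\binom nl\frac{(\xi-\zeta_l)_+^n}{n!},\qquad \zeta_l=-\lambda+\frac{2\lambda l}n .
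\]
This is the distribution function of a sum of $n$ independent uniform variables on $[-\lambda/n,\lambda/n]$. So $0\le m\le1$ and $m(\xi)+m(-\xi)=1$.

With $D=-i\partial_y$, apply Duhamel's formula to $m(D)\chi v$ from time $s_1$, and to $m(-D)\chi v$ from time $s_0$. By the Strichartz estimate, the data and $\chi F(v)$ contribute $O(b+S(I,r)^5)$.

On $y>2r$, the remaining source terms involve only the kernel
\[
H(\tau,z)=\int m(\xi)e^{i(z\xi+\tau\xi^2)}\,d\xi,\qquad 0<\tau\le1,\quad z\ge r/2,
\]
its $z$-derivative, and their conjugates. In the $l$th summand, rotate the contour to $\xi=\zeta_l+e^{i\pi/4}\rho$, $\rho>0$. Since $z+2\tau\zeta_l\ge z/2$, the exponential has modulus at most $e^{-\rho z/3}$. Hence
\[
|H|+r^{-1}|H_z|\lsm\Bigl(\frac n\lambda\Bigr)^n\Bigl(\frac3z\Bigr)^{n+1}\lsm\frac{4^{-n}}z .
\]
These terms contribute $O(\eps_0e^{-cr^2})$, which proves \eqref{step}.

Next we show that $S(I,2r_0)$ is small. Let
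\[
\Theta(\ell)=\sup\{S(J,2r_0\ell):J\subset I,\ |J|\le\ell^2\}.
\]
Rescale \eqref{step} with $r=r_0$, and split $J$ into four equal parts. This gives $\Theta(\ell)\lsm\eps_0+\Theta(\ell/2)^5$. Also $\Theta(\ell)\to0$ as $\ell\to0$, because $v\in L^5(I;L^{10})$. If $\eps_0$ is small, induction over dyadic $\ell$ gives $S(I,2r_0)=\Theta(1)\lsm\eps_0$.

Finally, \eqref{step} carries the bound $S(I,r)\le C_1(b+\eps_0e^{-cr^2/4})$ from $r$ to $2r$, provided $C_1$ is large and then $\eps_0$ is small. The lemma follows, with a smaller $c$.
\end{proof}

We use the lemma as follows. Let $R$ be large, with $\chi_R=0$ for $y\le R/2$ and $\chi_R=1$ for $y\ge R$. Let $\psi$ be a free solution with $\|\psi\|_{L^2}\lsm1$ and $|\psi|+|\psi_y|\lsm e^{-cR^2}$ on $I\times[R/2,R]$. Differentiating the pairing in $s$ gives
\begin{equation}\label{packet}
\bigl|\langle\chi_Rv(s_1),\psi(s_1)\rangle-\langle\chi_Rv(s_0),\psi(s_0)\rangle\bigr|\lsm b^5+e^{-c'R^2}.
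\end{equation}

\subsection{Testing the tail}
Let $\xi$ be very negative, depending only on $\xi_K$ and the constants above. Fix $N\ge10|\xi|+12$ in Proposition \ref{expand}, and let $A\in[|\xi|,|\xi|+1]$. For a large time $\tau$ put $R=A\sqrt\tau$ and
\[
v(s,y)=\Bigl(\frac{\sqrt\tau}s\Bigr)^{1/2}e^{iy^2/4s}\,u\Bigl(2\tau-\frac\tau s,\ 2A\tau+\frac{\sqrt\tau\,y}s\Bigr).
\]
This solves \eqref{nls} on an interval $(s_-,1]\subset(0,1]$, which corresponds to $T_-<t\le\tau$. The half-line $y>0$ corresponds to $x>2A\tau$.

For large $\tau$, the mass on this half-line is uniformly small. Near $T_-$ this is the hypothesis. On compact time intervals it follows from continuity, and for large $t$ from \eqref{conv}. Proposition \ref{expand} also gives
\[
\|v(1)\|_{L^2(y>0)}\lsm\tau^Ce^{-2(A-\xi_K)\tau}.
\]

Take $\psi(1,y)=e^{(i-1)(y-2R)^2/4}$. For $0\le s\le1$, $\psi(s)$ is a Gaussian of bounded width centered at $2R$. Apply \eqref{packet} on $[s_0,1]$ and let $s_0\downarrow s_-$. By hypothesis the terms at $s_0$ disappear. Since $A$ is large, we obtain
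\[
\int\chi_R\,u(\tau,x)\,e^{iAx}e^{-(x-4A\tau)^2/4\tau}\,dx=O(e^{-8A\tau}).
\]

Within this error we may replace $u$ by the finitely many monomials of $u_N$ with $\eta\le5$. We may then drop $\chi_R$, which equals $1$ for $x\ge3A\tau$, at a cost $O(e^{-cA^2\tau})$. The Gaussian integrals give
\[
\sum_{(k,\omega)}p_{k,\omega}(\tau)\,e^{\tau\Phi(k,\omega)}=O(e^{-8A\tau}),\qquad \Phi=-i\omega+4iA(k+A)-(k+A)^2,
\]
with polynomials $p_{k,\omega}$.

The difference of two of the $\Phi$ is a nonzero affine function of $A$. So we can choose $A$ to make them all distinct. For $W^+_\xi$ the polynomial is the constant $a_K(\xi)$, and
\[
\Re\Phi=2\xi-4A+1-(\xi+A)^2\ge-6A .
\]
By \eqref{indep}, $a_K(\xi)=0$. \qed

\section{Two solitons of arbitrary sizes}\label{S7}

We prove Theorem \ref{two}. Suppose that $u$ is a pure $2$-soliton. A soliton $R_j$ has mass $M(Q)$, momentum $\xi_jM(Q)$ and energy $\frac12\xi_j^2M(Q)$. By conservation, there are also two solitons at $t=-\infty$, with the same pair of velocities.

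By the symmetries we may assume that $\xi_2=-\xi_1=\delta/2$, and that $\kappa_2=1$ is the least of the four sizes. Theorem \ref{main} excludes $\kappa_1=1$. So $\kappa:=\kappa_1>1$.

\subsection{A fast tail}
Rates in the expansion of $u_N$ to the left of the first soliton are defined by reflection.

\begin{lem}\label{fast}
In one of the two unbounded gaps, for all large $N$, the expansion of $u_N$ contains a monomial with $\eta=1$ and $\gamma\in\{4\delta,6\delta\}$.
\end{lem}

\begin{proof}
The cascade meets soliton $1$ at $q=\delta,3\delta,\dots$ and soliton $2$ at $q=2\delta,4\delta,\dots$. By Theorem \ref{scat}, $a_2(\xi_2-2\delta)\neq0$. This wave has $\gamma=4\delta$ and exponent $\Om_*=4\delta^2-4i\delta$ at soliton $2$. It survives the iteration unless $\Om_*$ is also secondary.

A transferred exponent with $|\eta|<1$ satisfies $\Re\Om>\kappa_j^2-1+\gamma^2/4$. So neither it nor its mirror is primary.

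All exponents at soliton $2$, and all secondary exponents at soliton $1$, have $\gamma>2\delta$. Hence sums at soliton $2$ have $\gamma>4\delta$. So do transfers of secondary exponents with $|\eta|\ge1$, and transfers of mirrors of primary exponents. The only remaining source is the tail of $R_1$, whose exponent at soliton $2$ is
\[
\Om_1=\delta^2-\kappa^2+1-2i\kappa\delta.
\]
We have $\Om_1\ne\Om_*$, and $\Om_1=-\bar\Om_*$ only if $\kappa=2$ and $\delta^2=\frac35$. This proves the lemma except for these values.

For these values, the tail of $R_1$ is incident in the $g$-component at the exponent $\Om_*$. We include it in the initial approximation, using the solution of Proposition \ref{connect} with both incident amplitudes prescribed. This changes $a_2(\xi_2-2\delta)$ and $b_1(\xi_2+2\delta)$, and we continue \eqref{rec} from the new values.

The new values cannot both vanish. Otherwise $T$ would vanish at $1+\mu$, $1+\nu$, $1-\mu$ and $\mu-1$, which are distinct modulo $4$. Then $T=0$, although the incident amplitudes are nonzero.

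All secondary exponents at soliton $2$ now have $\gamma>4\delta$. So we are done if $a_2(\xi_2-2\delta)\ne0$. If not, then
\[
b_0(\xi_1+3\delta)=\tr\,b_1(\xi_2+2\delta)\ne0.
\]
This wave has $\gamma=6\delta$ and exponent $\frac{42}5-6i\delta$ at soliton $1$. A transfer of type (b) to soliton $1$ has $\gamma>4\delta$, and it has $|\eta|<1$ if $\gamma=6\delta$. A sum with $\gamma=6\delta$ is therefore a sum of three of the numbers $\pm\frac{18}5-2i\delta$. Its real part is $\pm\frac{18}5$ or $\pm\frac{54}5$. So $\frac{42}5-6i\delta$ is not secondary, and this wave survives.
\end{proof}

\subsection{Comparison of the two time directions}
After a reflection, the monomial of Lemma \ref{fast} lies in the right gap. Fix $B$ large, and then a large $N\ge5\kappa B+2$. Apply Proposition \ref{expand} to $u$ and to $\bar u(-t,x)$. This gives a forward and a backward expansion of $u$ to the right of $x=\delta|t|$.

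For a monomial in either expansion put $\ell(B)=\gamma+\eta B$. Let $\sigma$ be the least value of $\ell(B)$ over both expansions. The tail of the right soliton shows that $0<\sigma\le\kappa B$. Every monomial with $\ell(B)<5\sigma$ is free, because all monomials of $F(u_N)$ and of the residual have $\ell(B)\ge5\sigma$. Free forward monomials have $\Re k\le\xi_2$, and free backward monomials have $\Re k\ge\xi_1$.

\begin{lem}\label{match}
In either expansion, a monomial with $\ell(3B)<5\sigma$ has $\gamma\le2\eta\delta$.
\end{lem}

\begin{proof}
By time reversal it suffices to treat a forward monomial. Let $k_0$ be its wave number and $\xi=\Re k_0$. If $\gamma>2\eta\delta$, then $\xi<\xi_1$, so no free backward monomial has wave number $k_0$.

For large $\tau$, and $\beta\in[\delta+2B,\delta+3B]$, let $\psi$ be the free solution with
\[
\psi(\tau,x)=e^{i\xi x}e^{-(x-\beta\tau)^2/4\tau}.
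\]
Since $\xi<0$, its center stays to the right of $\beta\tau$ for $|t|\le\tau$. Its width is $O(\sqrt\tau)$.

Rescale $[-\tau,\tau]$ to unit length, with the origin at $x=(\delta+B)\tau$. Apply \eqref{packet} with $R=B\sqrt{\tau/8}$. Here $b\lsm\tau^Ce^{-\sigma\tau}$, and $e^{-c'R^2}\le e^{-5\sigma\tau}$ because $B$ is large.

At $t=\pm\tau$, replace $u$ by its monomials with $\ell(B)<5\sigma$, and drop the cutoff as in Section \ref{S6}. The error is $O(\tau^Ce^{-5\sigma\tau})$. Each of these monomials has the form $p(\partial_k)e^{i(kx-k^2t)}$ for a polynomial $p$. Its pairing with $\psi(t)$ is independent of $t$ and equals
\[
\sqrt{4\pi\tau}\,p(\partial_k)e^{\tau\Phi(k)},\qquad \Phi(k)=-ik^2+i\beta(k-\xi)-(k-\xi)^2 .
\]

For all but finitely many $\beta$, distinct $k$ give distinct $\Phi(k)$, and $\Phi'(k_0)\neq0$. The coefficient of $\sqrt\tau\,e^{\tau\Phi(k_0)}$ is then a nonzero polynomial in $\tau$. But $\Re\Phi(k_0)\ge-\ell(3B)>-5\sigma$, which contradicts \eqref{indep}.
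\end{proof}

A monomial with $\ell(B)=\sigma$ has $\ell(3B)\le3\sigma$. If $\gamma=0$, it belongs to a soliton, so $\eta\ge1$. Otherwise $\gamma\ge2\delta$, and Lemma \ref{match} again gives $\eta\ge1$. Hence $\sigma\ge B$.

The monomial of Lemma \ref{fast} now has $\ell(3B)\le6\delta+3B<5\sigma$. It also has $\gamma\ge4\delta>2\eta\delta$. This contradicts Lemma \ref{match}, and Theorem \ref{two} is proved. \qed

\end{document}
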